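\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bx}{\mathbf x}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\title{Lattice walks with arbitrary steps counted by winding number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count plane lattice walks by length, endpoint and winding number around a fixed point, for an arbitrary finite set of weighted steps. Each turn around the point receives a weight $\zeta$. We prove that the generating function is algebraic when $\zeta$ is a root of unity, and that it is not D-finite otherwise, unless the steps lie in a half-plane. In all cases it is D-algebraic. Results of this kind were known for some models with small steps, whose kernel defines an elliptic curve. Here the size of the steps, their symmetries and the genus of the curve are unrestricted. The approach comes from the enumeration of walks avoiding a quadrant.

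We also extend the algebraicity and D-algebraicity results to all doubly periodic graphs.
\end{abstract}

\section{Introduction}

In this paper we count lattice walks according to the number of times they turn around a point. The asymptotic side of this question is classical: Spitzer~\cite{Spitzer} found the limit law for planar Brownian motion, and B\'elisle~\cite{Belisle} for random walks. The exact side is recent. Budd~\cite{Budd} counted simple walks on the square lattice by winding angle, in terms of elliptic functions, and found algebraic series when the winding is weighted by suitable roots of unity.

Later, Elvey Price~\cite{EP20} solved the problem on four lattices using theta functions, and then studied small step walks on cones made of any number of quadrants~\cite{EP22}. Kenyon and Wilson~\cite{KW} computed the Green function of the double cover of $\Z^2$, and Shanin and Korolkov~\cite{SK} treated diffraction on such covers. All these works concern small steps, for which the kernel of the problem defines a curve of genus at most one. With larger steps the genus grows. In the quadrant, the known exact solutions then rely on the finiteness of a certain orbit, which is a rare property~\cite{BBM,BH}. To our knowledge, the nature of winding generating functions with arbitrary steps has remained open.

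We determine it for every step set. Let $\cS\subset\Z^2$ be finite, with a weight $p_s$ on each step $s$. Walks start from a fixed point $a\in\Z^2$ and are drawn with straight segments. Fix a point $\omega\in\R^2$ with $-1<\omega_2<0$ that lies on no segment $[b,b+s]$ with $b\in\Z^2$ and $s\in\cS$. The \emph{winding number} $w(\gamma)$ of a walk $\gamma$ is the number of times it crosses the ray $\omega+\R_+(1,0)$ upwards, minus the number of times it crosses it downwards. If $\gamma$ ends at $b$, the total angle by which it turns around $\omega$ is
\begin{equation}\label{angle}
\arg(b-\omega)-\arg(a-\omega)+2\pi w(\gamma),
\end{equation}
with arguments in $(0,2\pi)$. For $\zeta\in\C^*$, let
\[
W_b(t)=\sum_{\gamma:\,a\to b}p(\gamma)\,\zeta^{w(\gamma)}t^{|\gamma|},\qquad
W(x,y)=\sum_{b\in\Z^2}W_b(t)\,x^{b_1}y^{b_2},
\]
where $|\gamma|$ is the length of $\gamma$ and $p(\gamma)$ the product of the weights of its steps.

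\begin{theorem}\label{main}
Take any finite step set $\cS$ with positive weights, and any $\zeta\in\C^*$. The series $W(x,y)$ is D-algebraic, and the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $W(x,y)$ is algebraic;
\item[(ii)] $W(x,y)$ is D-finite;
\item[(iii)] $\zeta$ is a root of unity, or $\cS$ lies in a closed half-plane whose boundary contains the origin.
\end{enumerate}
Each series $W_b(t)$ is D-algebraic, and it is algebraic if $\zeta$ is a root of unity other than $1$.

For such a root of unity, the algebraic equations for $W(x,y)$ and $W_b(t)$ can be taken with coefficients in the field $k_0$ generated by $\zeta$ and the weights. All statements except $(ii)\Rightarrow(iii)$ hold for complex weights.
\end{theorem}

Thus no group or orbit enters the classification. Let $S(x,y)=\sum_s p_sx^{s_1}y^{s_2}$ be the step polynomial. Averaging over roots of unity gives the following decomposition.

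\begin{corollary}\label{modm}
Let $m\ge2$ and $r\in\Z$. The generating function of walks from $a$ to $b$ with winding number congruent to $r$ modulo $m$ differs from the D-finite series
\[
\frac1m\,[x^{b_1-a_1}y^{b_2-a_2}]\ \frac1{1-tS(x,y)}
\]
by an algebraic series. The generating function of such walks ending anywhere is algebraic.
\end{corollary}

This has the same shape as the results of Bousquet-M\'elou~\cite{BM16} and of Bousquet-M\'elou and Wallner~\cite{BMW} on walks avoiding a quadrant, and we take our main idea from there. In those papers, one removes from the unknown series one third of an explicit D-finite series, so that the rest has orbit sum zero. One then forms a cubic combination of its boundary sections, in which the two halves of the boundary separate, and algebraicity follows. Here the removed part is the term $\zeta=1$. For the other $m$th roots of unity, the $m$th powers of the boundary sections glue into a rational function on the kernel curve. The generalized quadratic method, which ends the proof in~\cite{BMW}, is replaced by the fact that torsion points of a Jacobian are algebraic. This is what frees the argument from any computation.

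Three other ingredients have earlier sources. Cutting the plane along a half-line and cancelling the kernel is done for the slit plane in~\cite{BMS}. Boundary relations on the kernel curve are the basis of~\cite{FIM}, and appear with a winding weight in~\cite{EP20}. Solving periodic difference equations with line bundles on a curve goes back to the theory of finite-gap operators~\cite{Krichever}.

The theorem also has an arithmetic consequence. It extends a feature of the values found in~\cite{KW}, which lie in $\Q(\sqrt2)$.

\begin{corollary}\label{proba}
Consider a centred random walk on $\Z^2$ with finitely many steps, whose probabilities are algebraic numbers. Stop it when it first returns to its starting point. For all $m$ and $r$, the probability that its winding number is congruent to $r$ modulo $m$ is an algebraic number.
\end{corollary}

\paragraph*{Outline of the paper}
Section~\ref{sec:gen} disposes of the easy cases and gives two functional equations. In Section~\ref{sec:sol} we solve them, and obtain all the algebraicity and D-algebraicity statements. Section~\ref{sec:non} proves the converse part of Theorem~\ref{main}. Periodic graphs and other variants are treated in Section~\ref{sec:more}.

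\paragraph*{Some definitions and notation}
We write $\bx^b=x^{b_1}y^{b_2}$, and often leave out the variable $t$. A series in $\C[x^{\pm1},y^{\pm1}][[t]]$ is \emph{algebraic} if it satisfies a non-trivial polynomial equation over $\C(x,y,t)$. It is \emph{D-finite} (resp.\ \emph{D-algebraic}) if it satisfies, in each variable, a non-trivial linear (resp.\ polynomial) differential equation over this field. Algebraic series are D-finite, and the coefficient of $\bx^b$ in $1/(1-tS)$ is D-finite~\cite{Lipshitz}.

We identify an array $(u_b)_{b\in\Z^2}$ with the series $u=\sum_bu_b\bx^b$, and set
\[
u^\up=\sum_{b_2\ge0}u_b\bx^b,\qquad u^\dn=\sum_{b_2<0}u_b\bx^b,\qquad \tilde u=u^\up+\zeta u^\dn .
\]
We say that $u$ is \emph{right-supported} if, for some $N$, it only contains monomials $x^iy^j$ with $i\ge-N$ and $|j|\le N$. It is \emph{left-supported} if the same holds with $i\le N$ instead of $i\ge -N$. It is \emph{$\rho$-summable} if $\sum_b|u_b|\rho^{b_1}<\infty$. Finally, $\T$ is the unit circle and $\A$ the annulus $1/2<|x|<2$.

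\section{Enumeration by winding number}\label{sec:gen}

\subsection{Interesting models}\label{sec:easy}

Two cases need no separate study.
\begin{itemize}
\item If $\zeta=1$, then $W(x,y)=\bx^a/(1-tS)$ is rational, and each $W_b$ is D-finite.
\item Suppose that a non-zero linear form $\ell$ is non-negative on $\cS$. A walk then consists of at most three consecutive pieces, on which $\ell$ is smaller than, equal to, and larger than $\ell(\omega)$. The first and last pieces turn around $\omega$ by at most $\pi$, and the middle one does not turn. By~\eqref{angle}, we have $|w(\gamma)|\le1$. Hence $W(x,y)$ is, for every $\zeta$, a linear combination of its values at the three cube roots of unity. Its algebraicity follows from the case of roots of unity.
\end{itemize}
From now on we assume that $\zeta\ne1$.

\subsection{Two functional equations}

For an array $u$, define
\[
(Tu)_b=\sum_{s\in\cS}p_s\,\zeta^{w(b-s,b)}\,u_{b-s},
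\]
where $w(b-s,b)\in\{-1,0,1\}$ is the winding number of the step from $b-s$ to $b$. Removing the last step of a walk, and then differentiating in $t$, gives
\begin{equation}\label{rec}
(1-tT)W=\bx^a,\qquad (1-tT)\,\partial_t^nW=n\,T\,\partial_t^{n-1}W\quad(n\ge1).
\end{equation}
Let $K(x,y)=1-tS(x,y)$ be the \emph{kernel}. Choose $t_0\in(0,1)$ such that
\[
t_0\max(|\zeta|,|\zeta|^{-1})\sum_s|p_s|\,2^{|s_1|+|s_2|}\le 1/2 .
\]
For $|t|<t_0$, the series $W$ and its derivatives converge absolutely on $\A\times\A$, and $K$ has no zero there. Moreover, $tT$ is a contraction on $\rho$-summable arrays for every $\rho\in(1/2,2)$. So $1-tT$ is injective on these arrays.

\begin{lemma}\label{support}
For every $n\ge0$, the series $K^{n+1}\partial_t^nW$ is right-supported, and $K^{n+1}\partial_t^n\widetilde W$ is left-supported.
\end{lemma}

\begin{proof}
By~\eqref{rec},
\[
KW=\bx^a+t\sum_{b,s}p_s\big(\zeta^{w(b,b+s)}-1\big)W_b\,\bx^{b+s}.
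\]
Only the steps that cross the ray contribute, so $KW$ is right-supported.

Now let $w'(\gamma)$ count the crossings of the opposite ray $\omega-\R_+(1,0)$, downwards minus upwards. Then $w-w'$ is the signed number of upward crossings of the whole horizontal line through $\omega$. For a walk from $a$ to $b$, this gives
\[
w'=w+\mathbf 1_{b_2<0}-\mathbf 1_{a_2<0}.
\]
Thus $\widetilde W$ is, up to a constant factor, the series obtained by using $w'$ instead of $w$. The same argument shows that $K\widetilde W$ is left-supported.

Finally, if $G=K^{n+1}\partial_t^nW$, then $K^{n+2}\partial_t^{n+1}W=K\partial_tG+(n+1)SG$. The same identity holds for $\widetilde W$, and we conclude by induction.
\end{proof}

\section{The solution}\label{sec:sol}

Only the support properties of Lemma~\ref{support} will matter, so we work in a more general setting. Let $k\subset\C$ be an algebraically closed field containing $\zeta$. Let $P\in k[x^{\pm1},y^{\pm1}]$ have no zero on $\A\times\T$. We call a series $u$ with complex coefficients \emph{admissible} if it converges absolutely on $\A\times\T$ and if, for some $n\ge1$,
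\[
F_+:=P^nu\ \text{ is right-supported}\qquad\text{and}\qquad F_-:=P^n\tilde u\ \text{ is left-supported}.
\]

\begin{proposition}\label{struct}
There exist an algebraically closed field $\K\subset\C$ of finite transcendence degree over $k$, a radius $\rho\in(1/2,2)$, and a $\K$-vector space $\cU$ of $\rho$-summable series, with the following properties.
\begin{enumerate}
\item[(a)] Every admissible series is a finite $\C$-linear combination of elements of $\cU$.
\item[(b)] The elements of $\cU$ have their coefficients in $\K$.
\item[(c)] As germs of functions of $x$ and $y$, they lie in a field of finite transcendence degree over $k$ that is stable under $\partial_x$ and $\partial_y$.
\item[(d)] If $\zeta$ is a root of unity, then $\K=k$ and the elements of $\cU$ are algebraic over $k(x,y)$.
\end{enumerate}
\end{proposition}

The proof occupies the next four subsections.

\subsection{Reduction to a function on the kernel curve}\label{sec:curve}

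Let $X$ be the compact Riemann surface associated with the curve $P=0$ in $(\C^*)^2$, after removing its vertical lines. It is defined over $k$, and it may be disconnected. We write $\C(X)$ for its ring of meromorphic functions, which contains $x$ and $y$.

Let $\Sigma_0\subset k\cup\{\infty\}$ be the finite set consisting of $0$, $\infty$, the zeros of the two extreme coefficients of $P$ in $y$, and the zeros of the discriminant in $y$ of the squarefree part of $P$. For $x\notin\Sigma_0$, the points $p\in X$ above $x$ correspond to the distinct non-zero roots $y(p)$ of $P(x,\cdot)$.

We cover $X$ by $X_+=\{|x|<2\}$ and $X_-=\{|x|>1/2\}$. Since $P$ has no zero on $\A\times\T$, their intersection is the disjoint union of two open sets: the \emph{small} points, where $|y|<1$, and the \emph{large} points, where $|y|>1$. A \emph{twisted function} is a pair $f=(f_+,f_-)$ of meromorphic functions on $X_+$ and $X_-$ such that
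\begin{equation}\label{twist}
f_-=\zeta f_+\ \text{ at small points},\qquad f_-=f_+\ \text{ at large points}.
\end{equation}

Twisted functions are the meromorphic sections of a line bundle. Every holomorphic line bundle on a compact Riemann surface has a non-zero meromorphic section~\cite[\S29]{Forster}. Hence there exists a twisted function $f$ that vanishes identically on no component of $X$. The other twisted functions are the products $gf$ with $g\in\C(X)$. The divisor of $f$ is well defined on $X$. We let $\Sigma$ be the union of $\Sigma_0$ and of the $x$-coordinates of the zeros and poles of $f$.

\subsection{A field of constants}

\begin{lemma}\label{field}
One can choose $f$, and an algebraically closed field $\K\subset\C$ of finite transcendence degree over $k$, such that:
\begin{itemize}
\item $\Sigma\subset\K\cup\{\infty\}$, and the function $(df/dx)/f$ belongs to $\K(X)$;
\item at each point above $\Sigma$, the Laurent expansions of $f_+$ and $f_-$ (where defined) in a local parameter taken from $\K(X)$ have coefficients in $\K$.
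\end{itemize}
If $\zeta^m=1$, one can take $\K=k$ and $f^m\in k(X)$.
\end{lemma}

\begin{proof}
The constants in~\eqref{twist} disappear in the logarithmic derivative, so $(df/dx)/f$ belongs to $\C(X)$. Adjoin to $k$ the finite points of $\Sigma$ and the coefficients of this function, and take the algebraic closure. Choose local parameters over this field at the finitely many points above $\Sigma$. Adjoin the leading coefficients of $f_\pm$ at these points, and take the algebraic closure again. The expansion of $f_\pm$ is determined by its leading term and its logarithmic derivative, so it has coefficients in the resulting field $\K$.

Suppose now that $\zeta^m=1$. Then $f_+^m=f_-^m$ by~\eqref{twist}, so that $f^m\in\C(X)$. On each component of $X$, the divisor of $f$ thus defines an $m$-torsion point of the Jacobian. The $m$-torsion of an abelian variety over $k$ is a finite scheme over $k$, so this point is defined over $k$. It is therefore the class of a divisor supported on $X(k)$; see~\cite{Milne}.

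After multiplying $f$ by an element of $\C(X)$, we may thus assume that its divisor is supported on $X(k)$. On each component, $f^m$ is then a constant multiple of an element of $k(X)$, and we rescale $f$ so that $f^m\in k(X)$. As $k$ is algebraically closed, an $m$th root of a Laurent series over $k$ has its coefficients in $k$. Finally, $df/f=d(f^m)/(mf^m)$.
\end{proof}

We fix $\rho\in(1/2,2)$ such that the circle $|x|=\rho$ avoids $\Sigma$. We define $\cU$ as the $\K$-span of the functions
\begin{equation}\label{basis}
q(x)\,y^j\qquad\text{and}\qquad e_{g,r}(x,y)=\sum_{p\text{ above }x}\frac{g(p)f_+(p)}{(y-y(p))^r}.
\end{equation}
Here $j\in\Z$ and $r\ge1$, the function $q\in\K(x)$ has its poles in $\Sigma$, and $g\in\K(X)$ has its poles above $\Sigma$. These functions are holomorphic near the torus $|x|=\rho$, $|y|=1$. We identify them with their Laurent expansions on this torus, which are $\rho$-summable.

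Let $p_1(x),\dots,p_d(x)$ be the points above $x$, for $x$ near $\rho$. The space $\cU$ lies in the field generated over $\K$ by $x$, $y$, the $y(p_i)$ and the $f_+(p_i)$. By Lemma~\ref{field}, this field is stable under $\partial_x$ and $\partial_y$. It is algebraic over $k(x,y)$ if $\zeta$ is a root of unity. This proves (c) and (d).

\subsection{An expression for admissible series}

Let $u$ be admissible. Then $F_+$ and $F_-$ are Laurent polynomials in $y$. The coefficients of $F_+$ are meromorphic for $|x|<2$, with no pole except at $0$. Those of $F_-$ are meromorphic for $|x|>1/2$, including at $\infty$, with no other pole. Solving for $u^\up$ and $u^\dn$ gives
\begin{equation}\label{halves}
(\zeta-1)P^nu^\up=\zeta F_+-F_-,\qquad (1-\zeta)P^nu^\dn=F_+-F_- .
\end{equation}
Since $\zeta\ne1$, both $u^\up$ and $u^\dn$ are rational in $y$ for $x\in\A$. The first has no pole in $|y|\le1$. The second has no pole in $|y|\ge1$ and vanishes at infinity.

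For $x\notin\Sigma_0$, write the partial fraction expansions
\begin{equation}\label{pf}
\frac{F_\pm}{P^n}=\sum_j q^\pm_j(x)\,y^j+\sum_{p\text{ above }x}\ \sum_{r\ge1}\frac{c_r^\pm(p)}{(y-y(p))^r},
\end{equation}
where all sums are finite. Each $q_j^\pm$ is a linear combination of the coefficients of $F_\pm$, with factors in $k(x)$ whose poles lie in $\Sigma_0$. The same holds for $c_r^\pm$, with factors in $k(X)$ whose poles lie above $\Sigma_0$. So $c_r^\pm$ is meromorphic on $X_\pm$, and has no pole away from $\Sigma_0$.

For $x\in\A$, the left-hand sides of~\eqref{pf} are $u^\up+u^\dn$ and $u^\up+\zeta u^\dn$. The polar parts at $y=0$ and at small points come from $u^\dn$. The polynomial part and the polar parts at large points come from $u^\up$. We draw two conclusions.
\begin{itemize}
\item We have $q_j^-=q_j^+$ for $j\ge0$, and $q_j^-=\zeta q_j^+$ for $j<0$. So $q_j^+$ extends meromorphically to the sphere. It is a rational function with poles in $\Sigma_0$.
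\item The pair $(c_r^+,c_r^-)$ is a twisted function. So it equals $g_rf$, where $g_r\in\C(X)$ has its poles above $\Sigma$.
\end{itemize}
A Riemann--Roch space attached to a divisor defined over $\K$ has a basis defined over $\K$. Hence~\eqref{pf} expresses $u$ as a $\C$-linear combination of the functions~\eqref{basis}. This proves (a).

\subsection{Extracting coefficients}

We now prove (b). For $q(x)y^j$ it follows from the residue theorem. Consider $e_{g,r}$, and expand it in $y$ on $\T$. The coefficient of $y^j$ is an integer multiple of $\sigma_{\rm large}$ if $j\ge0$, and of $\sigma_{\rm small}$ if $j<0$, where
\[
\sigma_{\rm large}(x)=\sum_{p\text{ large}}h(p)f_+(p),\qquad
\sigma_{\rm small}(x)=\sum_{p\text{ small}}h(p)f_+(p),\qquad h=g\,y^{-j-r}.
\]
The sums run over points above $x$. The function $h\in\K(X)$ has its poles above $\Sigma$.

These partial sums are not traces, but they are combinations of two traces. Let $\tau_\pm(x)$ be the sum of $hf_\pm$ over \emph{all} points above $x$. By~\eqref{twist},
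\[
\sigma_{\rm small}=\frac{\tau_--\tau_+}{\zeta-1},\qquad
\sigma_{\rm large}=\frac{\zeta\tau_+-\tau_-}{\zeta-1}.
\]
The coefficient of $x^i$ in $\tau_+$, expanded on $|x|=\rho$, is the sum of the residues of $hf_+x^{-i-1}dx$ at the points of $X$ with $|x|<\rho$. For $\tau_-$ it is minus the sum of the residues of $hf_-x^{-i-1}dx$ at the points with $|x|>\rho$. All these poles lie above $\Sigma$, so the residues belong to $\K$ by Lemma~\ref{field}. This proves (b), and Proposition~\ref{struct}.

\subsection{Back to $W(x,y)$}\label{sec:back}

Fix $t\in(0,t_0)$. We apply Proposition~\ref{struct} with $P=K$, taking for $k$ the algebraic closure of $k_0(t)$. By Lemma~\ref{support}, all the series $\partial_t^nW$ are admissible.

\begin{lemma}\label{descent}
For every $n\ge0$, the series $\partial_t^nW$, evaluated at $t$, belongs to $\cU$.
\end{lemma}

\begin{proof}
Let $\pi:\C\to\K$ be a $\K$-linear map with $\pi(1)=1$. We argue by induction on $n$. By (a), we can write $u=\partial_t^nW=\sum_i\lambda_ie_i$, with $\lambda_i\in\C$ and $e_i\in\cU$. By (b), applying $\pi$ to each coefficient of $u$ gives the array $\pi(u)=\sum_i\pi(\lambda_i)e_i$. This array lies in $\cU$, and in particular is $\rho$-summable.

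Now $u$ solves the system~\eqref{rec}. Each equation of this system involves finitely many unknowns and has coefficients in $\K$. Its right-hand side is in $\K$ too, by the induction hypothesis and (b). So $\pi(u)$ solves the same system. Since $1-tT$ is injective on $\rho$-summable arrays, $u=\pi(u)$.
\end{proof}

It remains to let $t$ vary. Suppose first that $\zeta$ is a root of unity. By (d), for each $t\in(0,t_0)$ there is a non-zero polynomial $\Pi$ with coefficients in $k_0$ such that $\Pi(t,x,y,W(x,y))=0$ for all $x,y\in\A$. There are only countably many such polynomials, so one of them works for uncountably many $t$. Since $W$ is holomorphic in $t$, this polynomial works for all $t$. Hence $W(x,y)$ is algebraic over $k_0(x,y,t)$. By (b) and (d) we also have $W_b(t)\in k$ for each $t$, and the same argument shows that $W_b$ is algebraic over $k_0(t)$.

Now let $\zeta\neq1$ be arbitrary. By (c) and Lemma~\ref{descent}, for each $t$, all partial derivatives of $W$ lie in a field of finite transcendence degree over $\Q$. So the successive derivatives of $W$ in any one of the variables $x,y,t$ satisfy a non-trivial polynomial relation over $\Q$. Again one relation holds for uncountably many $t$, hence identically. Thus $W(x,y)$ is D-algebraic. So is $W_b$, because all its derivatives at $t$ lie in $\K$.

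Together with Section~\ref{sec:easy}, this proves all of Theorem~\ref{main} except $(ii)\Rightarrow(iii)$.

\begin{proof}[Proof of Corollaries~\ref{modm} and~\ref{proba}]
The indicator of $w\equiv r \pmod m$ is $\frac1m\sum_{\zeta^m=1}\zeta^{w-r}$. For a fixed endpoint, the term $\zeta=1$ gives the D-finite series of Corollary~\ref{modm}, and the other terms are algebraic. For a free endpoint, we set $x=y=1$ in $W(x,y)$, which preserves algebraicity.

For Corollary~\ref{proba}, let $\nu$ be the first return time. It is almost surely finite, since a centred walk with bounded steps in the plane is recurrent. Let $w$ be the winding number at time $\nu$, and take $\zeta^m=1$ with $\zeta\ne1$. Cutting closed walks at their returns to $a$ gives
\[
\mathbb E\big[\zeta^wt^\nu\big]=1-1/W_a(t).
\]
This function is algebraic over $\overline\Q(t)$ and continuous on $[0,1]$. Its value $\mathbb E[\zeta^w]$ at $t=1$ is therefore an algebraic number. For $\zeta=1$ this value is $1$. We conclude by averaging over $\zeta$.
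\end{proof}

\section{When $\zeta$ is not a root of unity}\label{sec:non}

In this section the weights are positive, $\cS$ lies in no closed half-plane bounded by a line through the origin, and $\zeta$ is not a root of unity. We suppose that $W(x,y)$ satisfies a non-trivial linear differential equation in $x$ over $\C(x,y,t)$, and derive a contradiction.

The function $S(e^u,e^v)$ is strictly convex and proper on $\R^2$. Rescaling $x$, $y$ and $t$ changes the weights but does not affect our supposition. We may thus assume that $S$ reaches its minimum on $\R_{>0}^2$ at $(1,1)$, with $S(1,1)=1$. Then $K$ has no zero on $\T^2$ for $|t|<1$.

\subsection{A differential equation on the kernel curve}

Write $F_+=KW=\sum_{|j|\le N}F_j(x;t)y^j$ and $F_-=K\widetilde W$. The series $F_+$ satisfies a linear differential equation in $x$. By specializing $y$ to $2N+1$ generic values and interpolating, we see that each $F_j$ satisfies one too, over $\C(x,t)$. The roots $Y$ of $K(x,\cdot)$ are algebraic over $\C(x,t)$. Hence there is a non-zero operator $L\in\C(x,t)[\partial_x]$ that annihilates $F_+(x,Y;t)$ for every root $Y$.

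Let $X_t$ be the surface of Section~\ref{sec:curve} for $P=K$. Let $X_t^\circ$ be obtained by removing the points above $\Sigma_0$ and above the singularities of $L$. There is a finite set $B\subset\C$, containing $0$ and $1$, outside of which $L$ keeps its order, $K$ is squarefree, and the surfaces $X_t$ and $X_t^\circ$ form locally trivial families.

For $|t|<1$ and $t\notin B$, consider the cycle
\[
\Gamma_t=\{p\in X_t:\ |x(p)|=1,\ |y(p)|<1\},
\]
oriented by $x$. It depends continuously on $t$.

Suppose that $|t|<t_0$. By~\eqref{halves}, the restriction of $(F_+,F_-)$ to $X_t$ is a twisted function. Hence $F_+$ continues to a multivalued solution of $L$ on $X_t^\circ$. With a suitable sign convention for intersection numbers, continuation along a loop $\gamma$ multiplies this solution by
\begin{equation}\label{mult}
\zeta^{\,\gamma\cdot\Gamma_t}.
\end{equation}

\subsection{Turning around $t=1$}

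Take a real number $t_1<1$ very close to $1$, and write $\Gamma=\Gamma_{t_1}$. Let $\mu$ be the monodromy on $H_1(X_{t_1},\Z)$ along the circle centred at $1$ that passes through $t_1$.

\begin{lemma}\label{PL}
There is a component $Y$ of $X_{t_1}$, preserved by the monodromy, and an integer $c\ne0$, such that the part $\Gamma_Y$ of $\Gamma$ lying in $Y$ satisfies $\Gamma_Y\cdot\mu^n\Gamma=cn$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
The zeros of $1-S$ on $\T^2$ form the finite group $Z=\{z\in\T^2: z^s=1\text{ for all }s\in\cS\}$. Multiplication by $z\in Z$ preserves $S$ and $\Gamma$. The point $(1,1)$ is a non-degenerate critical point of $S$, and hence so is each $z\in Z$. The vanishing cycle at $(1,1)$ is the oval
\[
\delta=\{(x,y)\in\R_{>0}^2:\ t_1S(x,y)=1\},
\]
and the vanishing cycle at $z$ is $z\delta$. These cycles are disjoint.

By convexity, $\delta$ meets $\Gamma$ at exactly one point, where $x=1$ and $y<1$. At this point $x$ is a local coordinate, which is real along $\delta$ and has modulus $1$ along $\Gamma$. The intersection is thus transversal, and $\Gamma\cdot z\delta=\pm1$ for all $z\in Z$.

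Remove small balls around the points of $Z$. For all complex $t$ close to $1$, the rest of $X_t$ does not meet $\T^2$. So the part of $\Gamma_t$ outside the balls is defined, continuous and single-valued for all $t\neq1$ near $1$. The monodromy therefore changes $\Gamma$ only inside the balls. There the Picard--Lefschetz formula~\cite[Ch.~1]{AGV} applies, and gives
\[
\mu^n\Gamma=\Gamma+\epsilon n\sum_{z\in Z}(\Gamma\cdot z\delta)\,z\delta,
\]
where the sign $\epsilon$ depends only on conventions.

Let $Y$ be the component containing $\delta$. It is preserved by the monodromy, since $\delta$ is. We have $\Gamma_Y\cdot\Gamma=\Gamma_Y\cdot\Gamma_Y=0$. Hence $\Gamma_Y\cdot\mu^n\Gamma$ equals $\epsilon n$ times the number of cycles $z\delta$ contained in $Y$, and this number is positive.
\end{proof}

Join $t_1$ to a small open disc $\Delta$ close to $0$, by a path in $\{|t|<1\}\setminus B$. We take $\Delta$ disjoint from $B$. Transporting $Y$ along this path gives a component $Y_t$ of $X_t$ for $t\in\Delta$. The class of $\Gamma$ is transported to that of $\Gamma_t$.

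By Lemma~\ref{PL}, the cycle $\Gamma_t\cap Y_t$ is not null-homologous. So $Y_t$ contains both small and large points. Indeed, otherwise this cycle would be empty, or would bound $Y_t\cap\{|x|<1\}$.

\subsection{The solution does not vanish}

\begin{lemma}\label{nonzero}
If $\Delta$ is close enough to $0$, then for all but countably many $t\in\Delta$ the restriction of $F_+$ to $Y_t$ is not identically zero.
\end{lemma}

\begin{proof}
The polynomial $S$ contains both positive and negative powers of $y$. Take a small open disc $D\subset\A$ whose closure avoids the zeros of its two extreme coefficients in $y$. For $\varepsilon$ small, the function
\[
H(x,y)=F_+\big(x,y;1/S(x,y)\big)
\]
is holomorphic on each of the connected sets $U_0=D\times\{0<|y|<\varepsilon\}$ and $U_\infty=D\times\{|y|>1/\varepsilon\}$. For $t$ small, the points of $X_t$ above $D$ lie in $U_0\cup U_\infty$. Since $Y_t$ has both small and large points above every $x\in\A$, it meets both sets.

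Suppose that $H$ vanishes on $U_0$ and on $U_\infty$. Then, for $x\in D$ and small $t\neq 0$, the Laurent polynomial $F_+(x,\cdot)$ vanishes at all roots of $K(x,\cdot)$, which are simple. So $W=F_+/K$ is a Laurent polynomial in $y$, and $W_b=0$ whenever $|b_2|>N$. Now let $s$ be a vertex of the convex hull of $\cS$ with $s_2>0$. Exactly one walk of length $n$ ends at $a+ns$, so $W_{a+ns}\ne0$ for all $n$. This is a contradiction.

Hence $H$ is non-zero on one of the two sets. Its zero locus in this set has countably many irreducible components, and each of them lies in at most one curve $X_t$. The lemma follows.
\end{proof}

\subsection{Too many multipliers}

Choose generators $\gamma_1,\dots,\gamma_r$ of the fundamental group of $Y_t\cap X_t^\circ$. Transport them, together with $Y_t$ and the class of $\Gamma_t$, over the universal cover of $\C\setminus B$. The integers $n_i=\gamma_i\cdot\Gamma_t$ stay constant. The monodromy matrices $M_i(t)$ of $L$ along the $\gamma_i$ are locally holomorphic in $t$, up to simultaneous conjugation.

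The operator $L$ has a non-zero solution on $Y_t$ with multiplier~\eqref{mult} exactly when
\[
\bigcap_{i}\ker\big(M_i(t)-\zeta^{n_i}\big)\ne0 .
\]
This is a rank condition, so it defines an analytic subset of the universal cover. By Lemma~\ref{nonzero}, this subset is uncountable. It is therefore the whole cover.

We apply this at the points obtained by going to $t_1$ and turning $n$ times around $1$. For every $n\in\Z$, the operator $L$ at $t=t_1$ has a non-zero solution on $Y$ with multiplier $\gamma\mapsto\zeta^{\gamma\cdot\mu^n\Gamma}$. By Lemma~\ref{PL}, this character takes the value $\zeta^{cn}$ on the class $\Gamma_Y$. Since $\zeta$ is not a root of unity, these characters are pairwise distinct. The corresponding solutions are then linearly independent, which is impossible because $L$ has finite order.

Hence $W(x,y)$ is not D-finite, and Theorem~\ref{main} is proved.

\section{More models}\label{sec:more}

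Proposition~\ref{struct} allows any Laurent polynomial $P$, and so applies beyond the lattice $\Z^2$. Consider a directed graph drawn in the plane and invariant under $\Z^2$, with finitely many orbits of vertices and of edges. The edges are polygonal arcs that avoid $\omega$, and they may cross each other. We assume that the horizontal line through $\omega$ contains no vertex and no corner of an edge. Give the edges periodic complex weights, and then change the weights of finitely many edges arbitrarily.

We label the vertices by pairs $(b,i)\in\Z^2\times\{1,\dots,d\}$, compatibly with translations, so that $(b,i)$ lies above $\omega$ exactly when $b_2\ge0$. Let $W^{(i)}(x,y)$ count the walks from a fixed vertex to the vertices $(b,i)$, with the weight $\zeta^w\bx^b$ as before.

\begin{theorem}\label{periodic}
For $\zeta\ne1$, the series $W^{(i)}(x,y)$ and their coefficients in $x$ and $y$ are D-algebraic. They are algebraic if $\zeta$ is a root of unity.
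\end{theorem}

\begin{proof}
Let $W$ be the column vector of the $W^{(i)}$. Let $A(x,y)$ be the $d\times d$ matrix of Laurent polynomials that records the edges with their periodic weights. As in Lemma~\ref{support}, the vector $(I-tA)W$ is right-supported and $(I-tA)\widetilde W$ is left-supported. The modified edges only add finitely many monomials.

Let $P=\det(I-tA)$. For small $t$, it has no zero on $\A\times\T$. Multiplying by the adjugate of $I-tA$, and then differentiating in $t$, shows that each $\partial_t^nW^{(i)}$ is admissible for $P$. The step-by-step recurrence is again given by a contraction for small $t$. The arguments of Section~\ref{sec:back} now apply to each component.
\end{proof}

This covers the honeycomb and kagome lattices, and all other Archimedean lattices. Setting finitely many weights to zero, it covers walks winding around a deleted vertex, as in~\cite{Budd,EP20}, with arbitrary steps.

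It also covers several points $\omega_1,\dots,\omega_l$ with weights $\zeta_1,\dots,\zeta_l$. Indeed, one can use cuts that first join each $\omega_i$ to $\omega$ and then follow the same ray. Only finitely many edge weights then differ from the model with one point and $\zeta=\zeta_1\cdots\zeta_l$. So the series is algebraic as soon as this product is a root of unity other than $1$, whatever the individual factors.

To conclude, we point out two questions that our proof leaves open. When $\zeta$ is not a root of unity, Section~\ref{sec:non} concerns the series $W(x,y)$, and does not decide whether a given coefficient $W_b(t)$ is D-finite. When $\zeta$ is a root of unity, Section~\ref{sec:back} gives no bound on the degree of $W_b(t)$, and it would be interesting to know how it grows with the order of $\zeta$ and the size of the steps.

\begin{thebibliography}{99}

\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko. \emph{Singularities of Differentiable Maps, Volume II}. Birkh\"auser, 1988.

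\bibitem{Belisle} C.~B\'elisle. Windings of random walks. \emph{Ann. Probab.}, 17:1377--1402, 1989.

\bibitem{BH} P.~Bonnet and C.~Hardouin. Galoisian structure of large steps walks in the quadrant. arXiv:2405.03508, 2024.

\bibitem{BBM} A.~Bostan, M.~Bousquet-M\'elou and S.~Melczer. Counting walks with large steps in an orthant. \emph{J. Eur. Math. Soc.}, 23:2221--2297, 2021.

\bibitem{BM16} M.~Bousquet-M\'elou. Square lattice walks avoiding a quadrant. \emph{J. Combin. Theory Ser. A}, 144:37--79, 2016.

\bibitem{BMS} M.~Bousquet-M\'elou and G.~Schaeffer. Walks on the slit plane. \emph{Probab. Theory Related Fields}, 124:305--344, 2002.

\bibitem{BMW} M.~Bousquet-M\'elou and M.~Wallner. More models of walks avoiding a quadrant. In \emph{AofA 2020}, volume 159 of \emph{LIPIcs}, 2020.

\bibitem{Budd} T.~Budd. Winding of simple walks on the square lattice. \emph{J. Combin. Theory Ser. A}, 172:105191, 2020.

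\bibitem{EP20} A.~Elvey Price. Counting lattice walks by winding angle. \emph{S\'em. Lothar. Combin.}, 84B, 2020.

\bibitem{EP22} A.~Elvey Price. Enumeration of three quadrant walks with small steps and walks on other $M$-quadrant cones. arXiv:2204.06847, 2022.

\bibitem{FIM} G.~Fayolle, R.~Iasnogorodski and V.~Malyshev. \emph{Random Walks in the Quarter-Plane}. Springer, 1999.

\bibitem{Forster} O.~Forster. \emph{Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{KW} R.~W. Kenyon and D.~B. Wilson. The Green's function on the double cover of the grid and application to the uniform spanning tree trunk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56, 2020.

\bibitem{Krichever} I.~M. Krichever. Algebraic curves and non-linear difference equations. \emph{Russian Math. Surveys}, 33(4), 1978.

\bibitem{Lipshitz} L.~Lipshitz. The diagonal of a $D$-finite power series is $D$-finite. \emph{J. Algebra}, 113:373--378, 1988.

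\bibitem{Milne} J.~S. Milne. Abelian varieties, and Jacobian varieties. In \emph{Arithmetic Geometry}, Springer, 1986.

\bibitem{SK} A.~V. Shanin and A.~I. Korolkov. Sommerfeld-type integrals for discrete diffraction problems. \emph{Wave Motion}, 97, 2020.

\bibitem{Spitzer} F.~Spitzer. Some theorems concerning 2-dimensional Brownian motion. \emph{Trans. Amer. Math. Soc.}, 87:187--197, 1958.

\end{thebibliography}

\end{document}
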